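\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{examples}[thm]{Examples}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
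\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Og}{\mathbf{Og}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Ogus classes on abelian varieties and $1$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ogus conjectured that a de Rham class fixed by almost all crystalline Frobenii is a Hodge class. We prove this for every abelian variety over a number field with no geometrically simple factor of dimension divisible by $16$. More precisely, the Ogus realization is fully faithful on the tensor category generated by a $1$-motive, unless the abelian part is a counterexample of spin type to the Mumford--Tate conjecture.
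\end{abstract}

\maketitle

\section*{Introduction}
The Ogus realization of a motive over a number field is its de Rham cohomology together with the crystalline Frobenius at almost every place. Ogus \cite{Og} predicted that the classes fixed by these operators are the Hodge classes. This is the crystalline member of the family of fullness conjectures (see \cite[\S 7]{An}).

For homomorphisms of abelian varieties, fullness follows from an algebraicity theorem of Bost \cite{Bo}. Andreatta, Barbieri-Viale and Bertapelle \cite{ABB} extended it to homomorphisms of $1$-motives. Much less is known for tensors of higher degree. Ogus treated abelian varieties with complex multiplication, and products of elliptic curves are covered by \cite{Ka}. Tang \cite{Ta} deduced the conjecture from the Mumford--Tate conjecture for abelian varieties over $\Q$ with connected monodromy. She also proved it for simple abelian varieties of prime dimension with extra endomorphisms, and for simple abelian surfaces over Galois fields of odd degree. To our knowledge even abelian surfaces over a general number field were open.\\

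Our main result is Theorem \ref{main}. It implies that {\it the Ogus realization is fully faithful on the tensor category generated by a $1$-motive over a number field, provided that its abelian part has no geometrically simple factor of dimension divisible by $16$, or satisfies the Mumford--Tate conjecture.} In particular Ogus's conjecture holds for all products of abelian varieties of dimension at most $15$. The first hypothesis includes cases where the Mumford--Tate conjecture is not known (see Examples \ref{ex}).\\

We have to show that the Tannakian group of the Ogus realization is the Mumford--Tate group. There are three ingredients. The first is an inequality between the Hodge filtration and the Frobenius at a single place (Proposition \ref{slope}). The second says that the Galois action cannot always factor, as a tensor product, a representation of a simple factor of the Mumford--Tate group (Proposition \ref{tensor}). The third concerns the formal subscheme of the Siegel variety on which the Ogus classes remain in the Hodge filtration (Proposition \ref{leaf}). This formal leaf meets its Hecke translates at $p$ by way of Frobenius, and the divergence of $\sum(\log p)/p$ forces it to be algebraic. The passage from abelian varieties to $1$-motives uses the theorem of \cite{ABB}.

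Several ideas come from elsewhere. We use Frobenius tori as Tang does, and Deligne's auxiliary abelian varieties as Vasiu \cite{Va} and Commelin \cite{Co} do. The auxiliary functions are of Waldschmidt's type, and the determinant is of the type introduced by Laurent. Tubes around subvarieties of the special fibre appear in the proof of the isogeny theorem by Xie and Yang \cite{XY}. Lemma \ref{zero} combines Philippon's method \cite{Ph} with the monodromy arguments of Edixhoven and Yafaev \cite{EY}. Lemma \ref{jets} is a differentiation argument in the style of Ein, K\"uchle and Lazarsfeld. Section 4 is inspired by the arithmetic pseudoconcavity of Bost and Charles \cite{BC} and by Dobrowolski's use of Frobenius congruences.\\

We do not prove the conjecture for all abelian varieties. The remaining case is described in Definition \ref{exc}, and Remark \ref{stop} explains where the method stops.

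\subsubsection*{Notation}
Number fields are subfields of $\Qb\subset\C$. A place $v$ of residue characteristic $p$ comes with an embedding $\Qb\to\Qb_p$, and $\val(p)=1$. For an abelian variety $A$ we write $H=H^1_{\rm dR}(A/\Qb)$ and $\Fil=H^0(A,\Omega^1)\subset H$. We write $A_v$ for the reduction and $\pi$ for its Frobenius endomorphism. The letters $c,C$ in estimates denote positive constants which may change from line to line.

\section{Ogus groups}

\subsection{Three groups}\label{groups}
Let $\Og(K)$ be the category of finite dimensional $K$-vector spaces with a bijective semilinear Frobenius at almost every unramified place \cite[\S 1.1]{ABB}. Its colimit $\Og(\Qb)$ over all number fields is a $\Q$-linear Tannakian category, with a fibre functor over $\Qb$. An {\it Ogus class} of an object $V$ is an element of $\Hom(\mathbf 1,V)$. The {\it Ogus group} $G$ of $V$ is the Tannakian group of the category that $V$ generates.

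By \cite{De3}, the invariants of $G$ in a tensor space are $\Qb\otimes_\Q\{\text{Ogus classes}\}$, and $\fg=\Lie G$ is a subobject of $\End V$. Over a large enough number field, almost all linearized Frobenii belong to $G$.

Let $A\neq0$ be an abelian variety over a number field $K$. Let $G$ be the Ogus group of $H$, let $M$ be the Mumford--Tate group, with Lie algebra $\fm$, and let $L_\ell$ be the Zariski closure of the Galois image on $\ell$-adic cohomology. We take $K$ Galois over $\Q$ and enlarge it freely. In particular $L_\ell$ is connected. We use the following facts.

\begin{enumerate}
\item[(F1)] Hodge classes on abelian varieties are absolute Hodge classes \cite{De2}. They are Ogus classes and are respected by the $p$-adic comparison isomorphisms \cite[Thm.~4.14]{Og}, \cite{Bl}. Thus $M$, or an inner form which we also call $M$, acts on every realization, and it contains $G$ and $L_\ell$.
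\item[(F2)] The group $L_\ell$ is reductive and has the same commutant as $M$ \cite{Fa1}. Its simple factors are classical, and their highest weights on $H^1$ are minuscule \cite[Cor.~5.11]{Pi}.
\item[(F3)] The rank of $L_\ell$ does not depend on $\ell$. For a set of places of density one, $\pi$ generates a Zariski dense subgroup of a maximal torus of $L_\ell$ for $\ell\neq p$ \cite{Se}.
\item[(F4)] For almost all $v$ there is an element of $M(\Q)$ which is geometrically $M$-conjugate to $\pi$ in the $\ell$-adic realizations, $\ell\ne p$, and in the crystalline realization \cite[Cor.~2.3.1]{Ki2}.
\end{enumerate}

Call $v$ {\it good} if it is as in (F3), if $K_v=\Q_p$, and if $p$ is large enough. The set $\cP$ of primes $p$ such that all $v\mid p$ are good has positive density.

At a good place, the crystalline comparison turns $L_p$ into a subgroup $L_v\subset M$ acting on $H^1_{\rm dR}(A/K_v)$. It contains the Tannakian group $D_v$ of this filtered isocrystal. The group $D_v$ contains $\pi$ and a cocharacter splitting the Hodge filtration. By (F3), $\pi$ generates a maximal torus of $L_v$. It also follows that $\pi\in G^\circ$.

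\subsection{Standard abelian varieties}\label{standard}
Let $\fm_1$ be a simple ideal of $\fm_{\Qb}$ and $U$ a nontrivial irreducible $\fm_1$-module. Call $U$ {\it admissible} if the Hodge cocharacter has at most two eigenvalues on each Galois conjugate of $U$. Say that $U$ {\it occurs in $A$} if it is a tensor factor of an irreducible constituent of $H^1(A,\Qb)$. Such a module is admissible, and every $\fm_1$ has one.

We recall Deligne's construction \cite[2.3.9--2.3.10]{De1}. Let $U$ be admissible. Let $E$ be a CM field, Galois over $\Q$, so large that $\fm_1$ is defined over its real subfield $E^+$ and split over $E$. Let $N$ be the Weil restriction from $E^+$ to $\Q$ of the simply connected group with Lie algebra $\fm_1$. It acts on the $E$-form $U_E$ of $U$.

On each component $U_\tau$, for $\tau\colon E\to\C$, the Hodge cocharacter has either one eigenvalue or two consecutive ones. Shift them by a scalar so that they lie in $\{0,1\}$. When there is only one, choose opposite values at $\tau$ and $\bar\tau$. This makes $U_E$ a polarizable Hodge structure of type $\{(1,0),(0,1)\}$. It belongs to a Shimura datum of Hodge type for the group
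\[M'=N\cdot\{e\in E^\times: e\bar e\in\Q^\times\}.\]
So $U_E=H^1(A_U,\Q)$ for an abelian variety $A_U$, which we take principally polarized.

The Mumford--Tate groups of $A$ and $A_U$ have the same image in $N^{\rm ad}$. By (F1), $A_U$ has only countably many conjugates under $\operatorname{Aut}(\C/\Qb)$, so it is defined over $\Qb$. Applying (F1) to $A\times A_U$ shows that the Ogus groups of $A$ and $A_U$ have the same image in $N^{\rm ad}$, and likewise their $\ell$-adic groups.

\begin{defn}
An abelian variety of the form $A_U$ is called {\it standard}.
\end{defn}

Enlarging $E$ replaces $A_U$ by a power of itself, up to isogeny. For a standard $A$ we assume $E\subset K$. Then $M^{\rm ad}$ is $\Q$-simple and $H=\bigoplus_\tau U_\tau$. A single simple ideal $\fm_\tau$ of $\fm$ acts on $U_\tau$, irreducibly. We call $\tau$ {\it non-compact} if $0\neq \Fil\cap U_\tau\neq U_\tau$. Such a $\tau$ exists.

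We write $\fg_\tau$ and $\fl_{v,\tau}$ for the projections to $\fm_\tau$ of $\fg$ and $\Lie L_v$. For $\lambda\colon E\to\Qb_\ell$ we define $\fl_\lambda\subset\fm_\lambda\subset\fsl(U_\lambda)$ in the same way. By (F2), $U_\lambda$ is an irreducible minuscule $\fl_\lambda$-module. Hence, at a good place, $\pi$ has distinct eigenvalues on each $U_\tau$.

\begin{lemma}\label{twist}
Let $A$ be any abelian variety over $K$. Let $U$ be admissible, and let $U'$ be an irreducible module of a simple ideal of $\fm_{\Qb}$. View both as $\fm$-modules by projection. If $U$ and $U'$ become isomorphic over $\fg$, or over $\Lie L_\ell$ for some $\ell$, then they are isomorphic over $\fm$.
\end{lemma}
\begin{proof}
Choose a good place not above $\ell$, and let $T\subset M$ be the $\Q$-torus generated by the element in (F4). Then $U\simeq U'$ as $\Lie T$-modules. Since $T$ is rational, the same holds for all their Galois conjugates. The Hodge cocharacter is conjugate into $T$, because $L_v$ contains it. Thus $U'$ is admissible, and we can construct $A_U$ and $A_{U'}$ with the same field $E$ and the same shifts.

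The determinants over $E$ of the two Hodge structures have the same type, so they are isomorphic. Hence the Galois Lie algebra of $A\times A_U\times A_{U'}$ acts on $U_\lambda$ and $U'_\lambda$ with the same trace. It then has the same weights on both, so the two modules are isomorphic. By (F2) an isomorphism between them commutes with the Mumford--Tate group.
\end{proof}

\section{Frobenius and the Hodge filtration}
In Sections 2, 3 and 4 the abelian variety $A$ is standard, of dimension $g$.

\subsection{An inequality at one place}

\begin{propose}\label{slope}
Let $v$ be good. Let $\Xi\subset\Fil\cap U_\tau$ be a $\Qb$-subspace and $H_0\subset U_\tau\otimes\Qb_p$ a $\pi$-stable subspace. Then
\[\dim(\Xi_{\Qb_p}\cap H_0)\cdot\dim U_\tau\leq\dim\Xi\cdot\dim H_0 .\]
\end{propose}
\begin{proof}
Enlarge $E$ so that it contains the eigenvalues of $\pi$ and $b=\dim\Xi$ is less than $g$. Let $Q$ be the characteristic polynomial of $\pi$ on $H_0$, viewed over $E$ by means of $\tau$. Let $B\subset A_v$ be the image of a multiple of $Q(\pi)$, and put $\beta=\dim B$. Then $H_0$ restricts to zero in the crystalline cohomology of $B$, and $(g-\beta)/g=\dim H_0/\dim U_\tau$.

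Let $\eta_1,\dots,\eta_a$ be a basis of $\Xi_{\Qb_p}\cap H_0$. Suppose that $ag>b(g-\beta)$. Then there is a real number $\theta$ with
\begin{equation}\label{theta}
\theta>g/(g-b),\qquad \theta(g-\beta-a)<g-\beta .
\end{equation}

We work over a $p$-adic ring of integers $O$ over which everything is defined. The rigid cohomology of $B$ is the de Rham cohomology of its tube $]B[$ in $A^{\rm an}$ \cite{Be}. So $\eta_i=d\Lambda_i$ for an analytic function $\Lambda_i$ on $]B[$ with $\Lambda_i(0)=0$. The function $\Lambda_i(P+P')-\Lambda_i(P)-\Lambda_i(P')$ has zero differential on the connected tube of $B\times B$. Hence $\Lambda_i$ is a homomorphism, and it vanishes on torsion points.

Let $I$ be the ideal of $B$ in the abelian scheme $A_O$. Adjoin to $O$ a square root $\varpi$ of a uniformizer. Let $\cR$ be the completion of $\cO_{A_O}[I/\varpi]$ with respect to the ideal $\mathfrak J=(\varpi,I/\varpi)$. This is a sheaf of regular rings of dimension $g+1$ on $B$. The conormal bundle of $B$ in $A_v$ is trivialized by invariant forms. So the $\mathfrak J$-adic filtration, refined by the powers of $\varpi$, has graded ring $\cO_B[u_0,\dots,u_{g-\beta}]$.

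The $\Lambda_i$ are bounded on the closed tube of radius $|\varpi|$, so they are sections of $\cR[1/p]$. Let $\cR'$ be the $p$-torsion free quotient of $\cR$ that they define. It has dimension $g+1-a$, because the $\eta_i$ are everywhere independent. Its graded ring is a quotient of $\cO_B[u_0,\dots,u_{g-\beta}]$. The kernel is invariant under translation by the prime-to-$p$ torsion of $B$, which is Zariski dense. So the kernel is generated by polynomials with constant coefficients. It follows that $\cR'/\mathfrak J^e$ has a filtration with $O(e^{g+1-a-\beta})$ quotients, each isomorphic to $\cO_B$. For a fixed projective embedding of $A$ we obtain
\[\log\#H^0\bigl(B,(\cR'/\mathfrak J^e)(k)\bigr)\leq Ck^\beta e^{g+1-a-\beta}.\]

Take $k$ large and $e=\lfloor k^\theta\rfloor$. By \eqref{theta} this bound is $o(k^ge)$. There are at least $ck^g$ monomials of degree $k$ that are linearly independent on $A$. The box principle gives a nonzero integer combination $F$ of them, of logarithmic height $o(e)$, which vanishes in $\cR'/\mathfrak J^e$. Let $W=\Xi^\perp\subset\Lie A$. The $\Lambda_i$ vanish on the exponential of a small fixed ball in $W\otimes\Qb_p$. So $|F|\leq|\varpi|^e$ there.

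Let $T$ be the order of $F$ along $W$ at the origin. Philippon's zero estimate \cite[Thm.~2.1]{Ph} gives a nonzero quotient $A''$ of $A$ with $T^{\dim W''}\leq Ck^{\dim A''}$, where $W''$ is the image of $W$ in $\Lie A''$. If $\dim A''=g$ this says $T\leq Ck^{g/(g-b)}$. Otherwise $H^1(A'')\cap U_\tau=0$. Indeed $U_\tau$ is irreducible under $M$, and a rational Hodge substructure containing it contains all its conjugates. Then $W''=\Lie A''$ and $T\leq Ck$.

In both cases $T\log(T+k)=o(e)$. So a nonzero derivative of $F$ of order $T$ along $W$ is an element of a fixed number field of logarithmic height $o(e)$. By Cauchy's inequality its $p$-adic absolute value is at most $|\varpi|^eC^T$. This contradicts the product formula.
\end{proof}

\subsection{Irreducibility}

\begin{propose}\label{irr}
The group $G^\circ$ acts irreducibly on each $U_\tau$, and $\dim\fg_\tau$ does not depend on $\tau$. For good $v$ we have $D_v\subset G$. The Hodge filtration is split by a cocharacter $\mu$ of $G$.
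\end{propose}
\begin{proof}
By Chebotarev's theorem the semilinear Frobenii permute the $U_\tau$ transitively. They preserve $\fg$, so $\dim\fg_\tau$ is constant.

Let $V\subset U_\tau$ be a proper nonzero $G^\circ$-stable subspace. Proposition \ref{slope}, with $\Xi=V\cap\Fil$ and $H_0=V_{\Qb_p}$, gives $V\cap\Fil=0$. The same holds for the annihilator of $V$ in $U_{\bar\tau}$. Hence
\begin{equation}\label{compl}
U_\tau=V\oplus(\Fil\cap U_\tau).
\end{equation}

Suppose that $H$ is not semisimple in $\Og(\Qb)$. Its socle is stable under $E$, and its components all have the same dimension. By \eqref{compl} it is a complement to $\Fil$. Now $H$ is the Lie algebra of the universal vector extension of $A^\vee$, and Frobenius reduces to the $p$th power operation. By \cite[Thm.~2.3]{Bo}, a subspace stable under almost all these operations is the Lie algebra of an algebraic subgroup. That subgroup would split the universal extension, which is impossible. So $G$ is reductive (compare \cite[\S 2]{Ta}).

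Thus $G$ is the stabilizer of finitely many Ogus classes, which we may assume defined over $K$. They lie in $\Fil^0$ by \cite[Prop.~4.15]{Og}. Therefore $D_v\subset G$, and $\mu$ exists. If $U_\tau=V\oplus V'$ were a nontrivial decomposition under $G^\circ$, then $\Fil\cap U_\tau=(\Fil\cap V)\oplus(\Fil\cap V')=0$. This contradicts \eqref{compl}.
\end{proof}

\section{Hecke orbits}

\subsection{A zero estimate}
Let $\ell$ split completely in $E$, and let $M_1$ be a simple factor of $N_{\Q_\ell}$. Fix a neat level away from $\ell$. For $J'\subset M'(\Q_\ell)$ compact and open, let $Z_{J'}$ be the Shimura variety of $M'$ over $K$, and let $z$ be its dimension. The group $M'(\Q_\ell)$ acts on the right on the scheme $\tilde Z=\varprojlim Z_{J'}$.

Let $x\in\tilde Z$ be a point given by $A$. Let $J$ be the stabilizer of the Tate module and $\Gamma\subset J$ the Galois image. A power of the Hodge bundle $\omega$ embeds the minimal compactification of the Siegel variety in a projective space. Forms on that space give sections on $Z_J$. For $\gamma\in M_1(\Q_\ell)$ put $J_j=\gamma^jJ\gamma^{-j}$.

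\begin{lemma}\label{zero}
Suppose that $[\Gamma\cap J_a:\Gamma\cap J_a\cap J_b]\geq c\,\ell^{\,b-a}$ for $0\leq a\leq b$. Let $F$ be a form over $K$ of degree $k\geq2$ which does not vanish identically on the component of $Z_J$ through $x$. Then $F(x\gamma^j)\neq0$ for some $0\leq j\leq C\log k$.
\end{lemma}
\begin{proof}
Let $\xi$ be a scheme point of $\tilde Z$ and $P_\xi\subset M'(\Q_\ell)$ its stabilizer. Let $\deg_{J'}\xi$ be the degree over $K$, for $\omega$, of the closure of $\xi$ in the minimal compactification of $Z_{J'}$. These degrees have a positive lower bound, because there are finitely many conjugacy classes of maximal compact subgroups. By Galois theory and the projection formula,
\begin{equation}\label{volume}
\vol(P_\xi\cap J')\cdot\deg_{J'}\xi\quad\text{does not depend on }J',
\end{equation}
where $\vol$ is a Haar measure on $P_\xi$.

Suppose that $\xi$ specializes to $x$ and has dimension less than $z$. We claim that $P_\xi\cap M_1(\Q_\ell)J$ is compact. If $\xi=x$, then $P_\xi$ is generated by $\Gamma$ and by elements of $M'(\Q)$ commuting with $M$. The latter are central, since $M$ maps onto each geometric simple factor of $N^{\rm ad}$. This gives the claim for $x$.

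Now let $\dim\xi>0$. Let $N'\subset N$ be the connected algebraic monodromy group of a geometric component through $x$ of the closure of $\xi$. It is nontrivial, semisimple and normalized by $M$ \cite[Thm.~1]{An1}. Being defined over $\Q$, it maps onto every geometric simple factor of $N$. So $\Lie N'$ is a product of diagonals, for a partition of these factors into blocks of equal size. The geometric stabilizer is normal in $P_\xi$ and has Lie algebra $\Lie N'_{\Q_\ell}$. Thus $P_\xi$ normalizes $N'$.

If the blocks have at least two elements, the $M_1^{\rm ad}$-component of an element of $P_\xi$ is determined by another component, and the claim follows. Otherwise $N'=N$, and $P_\xi\cap M_1(\Q_\ell)$ is open in $M_1(\Q_\ell)$. It is a proper subgroup, because $xM_1(\Q_\ell)$ is dense in a component by strong approximation. So it is compact \cite{Pr}. Its normalizer in $M_1(\Q_\ell)J$ is then compact as well. This proves the claim.

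By the claim, $P_\xi\cap J_a$ and $P_\xi\cap J_b$ lie in a common compact open subgroup. So \eqref{volume} gives $\deg_{J_a\cap J_b}\xi\leq C\deg_{J_a}\xi\cdot\deg_{J_b}\xi$. On the other hand, the closure of $\xi$ in $Z_{J_a\cap J_b}$ contains at least $c\,\ell^{\,b-a}$ Galois conjugates of $x$ above one geometric point of $Z_{J_a}$. By B\'ezout's theorem,
\begin{equation}\label{growth}
\ell^{\,b-a}\leq C\deg_{J_a}\xi\cdot\deg_{J_b}\xi .
\end{equation}

Put $\rho_0=0$ and $\rho_{i+1}=\lceil C'(\rho_i+\log k)\rceil$, with $C'$ large. Suppose that $F(x\gamma^j)=0$ for $0\leq j\leq\rho_z$. For an interval $I\subset[0,\rho_z]$, let $X_I\subset\tilde Z$ be defined by the equations $F(\,\cdot\,\gamma^j)=0$, $j\in I$. Let $d_i$ be the maximum of $\dim_xX_I$ over the intervals of length $\rho_i$. Then $z>d_0\geq d_1\geq\dots\geq d_z\geq0$, so $d_i=d_{i+1}$ for some $i$.

Choose $I=[a,b]$ of length $\rho_{i+1}$ and a component of $X_I$ through $x$ of dimension $d_i$, with generic point $\xi$. It is also a component of $X_{I'}$, for $I'$ the initial or the final subinterval of length $\rho_i$. The set $X_{I'}$ is defined by forms of degree $k$ on a cover of $Z_J$ of degree at most $C^{\rho_i}$. So $\deg_{J_a}\xi$ and $\deg_{J_b}\xi$ are at most $C^{\rho_i+1}k^z$. This contradicts \eqref{growth}.
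\end{proof}

\subsection{Tensor products}
The norm of a form $F$ of degree $k$ at a point $(z_0:\dots:z_m)$ means $|F(z)|/\max|z_i|^k$.

\begin{lemma}\label{length}
Let $\cY$ be a strictly analytic Berkovich space without boundary over a $p$-adic field, of dimension at most $y$, with a morphism to $\PP^m$. Fix a compact subset of $\cY$. Among the forms of degree $k$ over $\Z$, those of norm at most $p^{-e}$ on this subset form a subgroup of index at most $\exp(C(k+e)^{y+1})$.
\end{lemma}
\begin{proof}
Cover the subset by finitely many affinoids $V$, each relatively compact in an affinoid $V'$ that maps into a standard chart. Choose affinoid generators $f_i$ of $V'$ with $|f_i|<1$ on $V$. Let $R$ be the image of $O\langle f\rangle$ in $\cO(V')$, where $O$ is the ring of integers. Let $\fa=(p,f)\subset R$. Then $\dim R\leq y+1$, so $R/\fa^j$ has length $O(j^{y+1})$. The elements of $\fa^j$ have absolute value at most $p^{-cj}$ on $V$. Finally, the dehomogenized forms of degree $k$ lie in $p^{-Ck}R$.
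\end{proof}

\begin{propose}\label{tensor}
The Lie algebra $\fl_\lambda$ is simple for some prime $\ell$ and some $\lambda\colon E\to\Qb_\ell$.
\end{propose}
\begin{proof}
Suppose not. Fix a good place $v$, and enlarge $E$ so that $E[\pi]=E^u$, where $u=\dim U$. The multiplicative relations among the eigenvalues of $\pi$ define a subspace $\ft$ of the trace zero part of $\Q^u\subset E[\pi]$. It spans a Cartan subalgebra of each $\fl_{v,\tau}$, and of each $\fl_\lambda$ with $\ell\neq p$. Identify $\ft$ with its dual by the trace form. In each of these Lie algebras, the weight polytope of $U$ is the product of the weight polytopes of the simple factors. So the direction of any edge lies in a single simple factor.

Choose a non-compact $\tau$. A cocharacter of $L_v$ splitting the filtration has two weights on $U_\tau$. It is therefore trivial on all simple factors of $\fl_{v,\tau}$ but one. Choose the direction $X\in\ft$ of an edge belonging to a factor on which it is trivial, and scale so that $X\in\End(A_v)$. Then $X$ is not scalar on $U_\tau$, and it preserves $\Fil\cap U_\tau$. It is fixed by the Rosati involution, which acts on $E^u$ by complex conjugation.

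Choose $\ell\neq p$ split in $E$, and choose $\lambda$. Then $L_\ell$ is split. As $\fl_\lambda$ is not simple, one of its simple factors commutes with $X$. Let $L_1$ be the corresponding subgroup of the factor $M_1$ of $N_{\Q_\ell}$ that acts on $U_\lambda\oplus U_{\bar\lambda}$. It commutes with $X$ and is normalized by $\Gamma$. So the set $\Sigma=xL_1(\Q_\ell)\subset Z_J$ is Galois stable. Each point of $\Sigma$ is an abelian variety that is $\ell$-isogenous to $A$. It is defined over an unramified extension at $p$, its reduction has the endomorphism $X$, and $X$ preserves the $\tau$-component of its Hodge filtration.

We next place $\Sigma$ in an analytic space of dimension less than $z$. Choose a large level $n$ prime to $p\ell$, and enlarge $K$ accordingly. Over the special fibre of the Siegel variety, consider the endomorphisms that have the same Rosati norm as $X$ and the same matrix on $n$-torsion. Their moduli scheme is finite and unramified. Two of them at the same point differ by a multiple of $n$, so they are equal. Thus the moduli scheme is a closed subscheme. Write its support as a finite union of smooth locally closed subvarieties $Y_i$, each the complement of a hypersurface in its projective closure.

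The Gauss--Manin connection is an overconvergent $F$-isocrystal \cite[Thm.~5]{Be}. On $Y_i$, the element $X$ is an endomorphism of the underlying convergent $F$-isocrystal. On a smooth variety, the functor from overconvergent to convergent $F$-isocrystals is fully faithful \cite[Thm.~1.1]{Ke}. So $X$ extends to a horizontal endomorphism over a strict neighbourhood of the tube of $Y_i$. The unramified points of this tube lie in a compact subset of the interior of that neighbourhood.

Pull the interior back to $Z_J^{\rm an}$, and keep the connected components that contain a point of $\Sigma$ reducing to $Y_i$. On them $X$ commutes with $E$ and is not scalar on $U_\tau$. Let $\cY_i$ be the closed analytic subspace where $X$ preserves $\Fil\cap U_\tau$.

We claim that $\dim\cY_i<z$. Otherwise, since the period map is \'etale, $X$ would preserve all translates of $\Fil\cap U_\tau$ under the simple group acting on $U_\tau$. As $U_\tau$ is minuscule, each highest weight line is an intersection of such translates. So all highest weight vectors would be eigenvectors, and $X$ would be scalar.

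Thus $\Sigma$ lies in a compact subset of $\bigsqcup\cY_i$, a space without boundary of dimension at most $z-1$. Take $ck^z$ monomials of degree $k$ that are linearly independent on the component of $Z_J$ through $x$. By Lemma \ref{length} and the box principle, they have a nonzero integer combination $F$, of logarithmic height at most $k$, whose $p$-adic norm on $\Sigma$ is at most $\exp(-ck^{1+1/z})$.

The point $x\gamma^j$, for fixed $\gamma\in L_1(\Q_\ell)$, has height $O(1+j)$. This follows from the isogeny formula and the comparison of heights in \cite{Fa1}. All its conjugates over $K$ lie in $\Sigma$. So the product formula gives $F(x\gamma^j)=0$ for $0\leq j\leq ck^{1/z}$.

Take $\gamma=\alpha^\vee(\ell)$ for a root $\alpha$ of $L_1$. The group $\Gamma$ contains an open subgroup of the corresponding root group of $L_\ell$. Hence the hypothesis of Lemma \ref{zero} holds, and that lemma gives a contradiction for large $k$.
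\end{proof}

\section{Formal leaves}

\subsection{Interpolation of jets}

\begin{lemma}\label{jets}
Let $\cX\subset\PP^m$ be a smooth quasi-projective variety over $\Qb$ and $\Sigma\subset\cX$ a finite set. At each $y\in\Sigma$ let $V_y$ be a smooth formal subscheme of dimension $d$ containing no branch of an algebraic curve. Suppose that there are algebraic vector fields $D_1,\dots,D_d$, regular at $\Sigma$, which are tangent to each $V_y$ and span $T_yV_y$. Let $\epsilon>0$. Then there are arbitrarily large $n$, and $k\leq\epsilon n$, such that forms of degree $k$ take arbitrary jets of order less than $n$ on all the $V_y$ simultaneously.
\end{lemma}
\begin{proof}
We may assume that $\epsilon<1$ is rational. Let $\fa_q$ be the ideal of functions vanishing to order $q$ on each $V_y$. Its colength is $O(q^d)$. We claim that for large $q$ every irreducible curve $Y$ in the closure of $\cX$ satisfies $\ord_Y\fa_q\leq\epsilon q\deg Y$. Here $\ord_Y$ is the colength on the normalization.

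Work in an affine chart containing $\Sigma$, and clear denominators in the $D_i$. Then each $D_i$ raises degrees by at most a constant $C$. Put $j=\lfloor\epsilon q/4(C+1)\rfloor$, and suppose that $Y$ violates the claim. Let $F\in\fa_q$ be a polynomial of degree at most $j$. For $|\alpha|\leq j$, the polynomial $D^\alpha F$ has degree at most $\epsilon q/4$ and lies in $\fa_{q-j}$. Since $\ord_Y\fa_{q-j}\geq\frac12\ord_Y\fa_q$, it vanishes on $Y$ by B\'ezout's theorem.

The curve $Y$ meets $\Sigma$. It is not tangent to the span of the $D_i$, since otherwise a branch would lie in some $V_y$. So at a general point of $Y$ the flows of the $D_i$ sweep out, from $Y$, a smooth germ of dimension $d+1$. Every $F$ as above vanishes on this germ to order greater than $j$. Choose $d+1$ affine coordinates that are coordinates on the germ. No nonzero polynomial of degree at most $j$ in them can lie in $\fa_q$. Thus $j^{d+1}=O(q^d)$, uniformly in $Y$. This is false for large $q$, and the claim follows.

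Blow up $\fa_q$ in the closure of $\cX$, with exceptional divisor $D$ and hyperplane class $h$. The claim says that $\epsilon qh-D$ is nef. So $2\epsilon qh-D$ is ample, and $H^1(\fa_q^i(2\epsilon qi))=0$ for all large and divisible $i$. Since $\fa_q^i\subset\fa_{qi}$, this proves the lemma with $2\epsilon$ in place of $\epsilon$.
\end{proof}

\subsection{The leaf of the Ogus group}

\begin{propose}\label{leaf}
Suppose that $\fg_\tau=\fl_{v,\tau}$ over $\Qb_p$, for every good $v$ and every non-compact $\tau$. Then $\fg_\tau=\fm_\tau$ for all $\tau$.
\end{propose}

The proof occupies the rest of this section. Let $\fh\subset\fm$ be the sum of the centre and of the projections of $\fg$ to the simple ideals. It is stable under almost all Frobenii and contains the derivative of $\mu$. By Proposition \ref{irr} it is reductive and equal to its normalizer in $\fm$. We suppose that $\fh\neq\fm$ and seek a contradiction.

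Let $s$ be the orthogonal projector of $\End H$ onto $\fh$. It is an Ogus class. Let $\fu\subset\fh$ be the part of weight $-1$ for $\mu$, and put $d=\dim\fu\geq1$. We assume that these data and $A[12]$ are defined over $K$.

Let $S$ be the Siegel scheme of level $12$ over $\Z[1/6]$, with its de Rham bundle $\mathcal H$. Trivialize $\mathcal H$ by the connection on the formal neighbourhood of $A$ in $S_K$. The {\it leaf} $V$ is the formal subscheme on which $s$ and the Hodge tensors defining $M$ stay in $\Fil^0$. A nearby filtration has the form $\exp(X)\Fil$ with $X$ of weight $-1$. A tensor of weight zero lies in its $\Fil^0$ exactly when it is killed by $X$. So the period map identifies $V$ with the germ of $\exp(\fu)\Fil$. Choose regular functions $t=(t_1,\dots,t_d)$ near $A$ that are coordinates on $V$ centred at $A$.

\begin{lemma}\label{integral}
For almost all $v$, the leaf comes from a closed formal subscheme $\operatorname{Spf}R_v$ of the deformation space of $A_v$, with $R_v=\cO_{K_v}[[t]]$. If $v$ is good, the Hasse invariant vanishes to order at most $g$ in $R_v/p$.
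\end{lemma}
\begin{proof}
We use Faltings's description of the universal deformation \cite[\S 7]{Fa2}, \cite[\S 1.5]{Ki1}. Its base is the completion of the unipotent group opposite to $\Fil$. Its crystal has constant module and filtration. Its Frobenius is $u\circ(\varphi\otimes\sigma)$, where $u$ is the tautological element, $\varphi$ is the Frobenius of $A_v$, and $\sigma$ raises the coordinates to the $p$th power.

Choose linear coordinates adapted to $\fu$ and restrict to $\exp(\fu)$. Call the resulting ring $R_v$. A constant tensor fixed by $\varphi$ and $\exp(\fu)$ is Frobenius invariant over $R_v$. Its covariant derivative is Frobenius invariant too, so it vanishes to arbitrarily high order at the origin. Hence such a tensor is horizontal. This applies to the polarization, to $s$ and to the Hodge tensors. So the generic germ of $R_v$ lies in $V$, and it equals $V$ for dimension reasons. The $t_i$ are coordinates on $R_v$ for almost all $v$.

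If $v$ is good, then $\varphi=h\mu(p)$ for an integral point $h$ of the connected reductive group with Lie algebra $\fh$. Let $H^0$ be the weight zero space of $\mu$. The Hasse invariant is the determinant of the map $hH^0\to H/u^{-1}\Fil$ modulo $p$. It is a polynomial of degree at most $g$ on $\fu$. The subspaces $u^{-1}\Fil$ are dense in the orbit of $\Fil$. That orbit contains $h\Fil$, which is transverse to $hH^0$. So the polynomial is nonzero.
\end{proof}

Let $\cX\to S$ be the total space of $\End(\End\mathcal H)$. The horizontal section $s$ lifts the leaf to a germ $x(t)=(A_t,s)$ in $\cX$. For a Lagrangian subgroup $B\subset A[p]$, the isogeny gives another germ $x_B(t)=(A_t/B,s)$. We write $x_0=x$.

\begin{lemma}\label{nocurve}
Any finite collection of these germs with distinct origins satisfies the hypotheses of Lemma \ref{jets}.
\end{lemma}
\begin{proof}
Split the Hodge filtration on an affine open set containing the origins. The Kodaira--Spencer map makes $T_S$ a direct summand of $\End\mathcal H$. A point of $\cX$ then induces an endomorphism $\bar s$ of $T_S$. Along each germ, $\bar s$ is a projector onto its tangent space. Take for $D_i$ the horizontal lifts of $\bar s\theta_i$, for general vector fields $\theta_i$ on $S$.

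Suppose that an algebraic curve has a branch in one of the germs. Then $s$ is horizontal on the whole curve, and the generic Mumford--Tate group of the curve is $M$. Its connected monodromy group is a nontrivial normal subgroup of $M^{\rm der}$ \cite[Thm.~1]{An1}. So it equals $M^{\rm der}$. It fixes $s$, so $\fh$ is an ideal of $\fm$. This gives $\fh=\fm$, contrary to assumption.
\end{proof}

\subsection{Frobenius as a Hecke correspondence}
We discard finitely many primes from $\cP$ whenever convenient. They all satisfy $p\equiv1\pmod{12}$.

\begin{lemma}\label{glue}
For each $p\in\cP$ there is a set $Y_p$ of Lagrangian subgroups of $A[p]$ with the following properties.
\begin{enumerate}
\item We have $\#Y_p\leq Cp^d$. The set $Y_p$ is stable under the Galois group of $K$ and under the fundamental group of $\Spec R_v[1/p]$, for every $v\mid p$.
\item For one place $v\mid p$ there are points $\xi,\xi'$ of $R_v$ in a complete valued field, and $B$ in the fibre of $Y_p$ at $\xi'$, with $x(\xi)=x_B(\xi')$. Here $\xi$ induces the Gauss valuation with $\val(t_i)=1/(2p)$, and $\val t_i(\xi')\geq1/2$.
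\item The origins of $x$ and of all the $x_B$, for $B\in\bigcup_pY_p$, are distinct.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\fh_p\subset\fm\otimes\Q_p$ be the sum of the centre and of the projections of $\Lie L_p$ to the geometric simple ideals. Let $\mathbf N$ be its normalizer in $M$. This is a reductive group with Lie algebra $\fh_p$. Let $\mathbf K\subset\mathbf N(\Q_p)$ be the stabilizer of the Tate module. It contains the Galois image.

Let $v\mid p$. The crystalline form of $\fh_p$ agrees with $\fh$ on the non-compact factors, by the hypothesis of Proposition \ref{leaf}. So its projector is fixed by Frobenius, by $\mu$ and by $\exp(\fu)$. By the proof of Lemma \ref{integral}, this projector and the Hodge tensors are horizontal Frobenius invariant sections of $\Fil^0$ over $R_v$. Such sections correspond to tensors in the Tate module that are invariant under the fundamental group of $\Spec R_v[1/p]$. The correspondence is compatible with the crystalline comparison at classical points \cite[\S\S 6--7]{Fa2}. Hence that fundamental group acts through $\mathbf K$, for every $v\mid p$.

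Now fix $v$. Let $\mathcal U$ be the connected affinoid on which $\val(t_i)=1/(2p)$ and a lift of the Hasse invariant has its Gauss valuation. That valuation is at most $g/(2p)\leq1/4$. By \cite{Fg}, the family over $\mathcal U$ has a canonical subgroup $B^{\rm can}$. It is Lagrangian, it is congruent to the kernel of Frobenius modulo $p^{3/4}$, and it is the reduction of the Hodge--Tate filtration.

For a classical point $u\in\mathcal U$ put $A_{u'}=A_u/B^{\rm can}$. Then $u'$ is congruent modulo $p^{3/4}$ to the Frobenius image of $u$. So it is congruent modulo $p^{1/2}$ to the origin. The isogeny $A_u\to A_{u'}$ reduces to $\pi$, so it preserves all the crystalline tensors above. Hence they lie in $\Fil^0$ at $u'$. On the polydisc of radius $p^{-1/2}$ the period map is an isomorphism onto a polydisc, and this condition cuts out a linear subdisc of dimension $d$. That subdisc is the leaf. Thus $u'$ is a point of $R_v$ with $\val t_i(u')\geq1/2$.

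Let $B\subset A_{u'}[p]$ be the kernel of the dual isogeny. Then $x_B(u')=x(u)$, since $p\equiv1\pmod{12}$. Transport $B$ to the origin and let $Y_p$ be its $\mathbf K$-orbit. This does not depend on $u$, because $\mathcal U$ is connected. Taking for $\xi$ the Gauss point of $\mathcal U$ gives (2). The stability in (1) is clear.

To count $Y_p$, transport the Tate modules at $u$ and $u'$ to the origin. The isogeny becomes an element $\gamma\in\mathbf N(\Q_p)$. Since $\mathbf N(\Q_p)$ is unimodular,
\[[\mathbf K:\mathbf K\cap\gamma\mathbf K\gamma^{-1}]=[\mathbf K:\mathbf K\cap\gamma^{-1}\mathbf K\gamma].\]
So the orbits of $B$ and $B^{\rm can}$ have the same size. The $\mathbf N$-orbit of the Hodge--Tate filtration at $u$ is a projective variety of dimension $d$, of degree bounded in terms of $g$. Its reduction modulo $p$ has the same dimension and degree. So the reduction has at most $Cp^d$ points over $\F_p$, and these include the orbit of $B^{\rm can}$. This proves (1).

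For (3), suppose that $x_B$ and $x_{B'}$ have the same origin, with $B\in Y_p$. The isomorphism $A/B\simeq A/B'$ is an element $\alpha\in\End(A)\otimes\Q$. It commutes with $\mathbf K$ and extends along the leaf. If $B'=\kappa B$ with $\kappa\in\mathbf K$, then $\alpha^j$ identifies $A/B$ with $A/\kappa^jB$. So a power of $\alpha$ is a polarized automorphism, and $\alpha$ has finite order. The level structure gives $\alpha=1$ and $B=B'$.

If instead $B'$ has order prime to $p$, then $\alpha$ identifies the $p$-adic Tate modules of $A/B$ and $A$. So $Y_p=\{B\}$, and the $p$-divisible groups of $A_u$ and $A_{u'}$ are isomorphic. The second is a constant deformation modulo $p^{1/2}$, and the first is not. This is a contradiction.
\end{proof}

\subsection{The determinant}

\begin{proof}[Proof of Proposition \ref{leaf}]
Choose sections $z_0,\dots,z_m$ over $\Z[1/6]$ of a power of $\omega$ which embed $\cX_\Q$ in $\PP^m$. Evaluate them on $x_B(t)$, pull back by the isogeny, and divide by a fixed local generator at $A$. This gives power series $z_{i,B}(t)$ with algebraic coefficients, which depend Galois equivariantly on $B$.

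There is a finite set $\mathcal S$ of places, independent of $p$ and containing the infinite ones, such that $z_{i,B}$ is integral outside $\mathcal S$ and $p$, for $B\in Y_p$. This follows from Lemma \ref{integral}, since $A_t[p]$ is \'etale away from $p$.

At each place of $\mathcal S$, all the series converge on a polydisc independent of $p$. At an infinite place this is clear. At a finite place, of residue characteristic $\ell$, rescale $t$ so that the germ $x(t)$ is defined over $\cO_{K_v}[[t]][1/\ell]$. The level structure makes $A_t$ semistable at the generic point of the special fibre. So $A_t[p]$ is tamely ramified there. By Abhyankar's lemma it becomes constant after an extension of scalars, which gives the assertion.

Fix a finite subset $\cP_0\subset\cP$, and then $\epsilon>0$. By Lemmas \ref{jets}, \ref{nocurve} and \ref{glue}(3), there are arbitrarily large $n$, and $k\leq\epsilon n$, such that forms of degree $k$ take arbitrary jets of order less than $n$ on $x$ and the $x_B$, $B\in Y_p$, $p\in\cP_0$. Put $n_p=\lceil n/p\rceil$. Consider the pairs
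\[(0,\alpha)\ \text{ with }|\alpha|<n,\qquad (B,\alpha)\ \text{ with }B\in Y_p,\ |\alpha|<n_p .\]
Choose as many monomials $F$ of degree $k$ as there are pairs, so that the matrix of the coefficients of $t^\alpha$ in $F(z_B(t))$ has nonzero determinant $\Delta$. The Galois group permutes the rows, so $\Delta^2\in K$.

Below, $\cE$ denotes a term $O(\epsilon n^{d+1})$ whose constant may depend on $\cP_0$. The constants $c,C$ do not depend on $\cP_0$. By Lemma \ref{glue}(1), the sum of $|\alpha|$ over all rows is at most $Cn^{d+1}(1+\sum_{\cP_0}1/p)$. So Cauchy's inequality gives
\begin{equation}\label{cost}
\log|\Delta|_v\leq Cn^{d+1}\Bigl(1+\sum_{p\in\cP_0}\frac1p\Bigr)+\cE\qquad(v\in\mathcal S).
\end{equation}
Outside $\mathcal S$ and $\cP_0$ we have $|\Delta|_v\leq1$.

Let $v\mid p$ with $p\in\cP_0$. By Lemma \ref{glue}(1), $Y_p$ defines a finite \'etale algebra over $R_v[1/p]$. Let $R'$ be the normalization of $R_v$ in it. The families $(z_{i,B})_{B\in Y_p}$ are elements $z'_i\in p^{-b}R'$, for some $b$. Choose $R_v$-linear maps $\lambda_j\colon R'\to R_v$ that form a basis of the dual of $R'[1/p]$ at the origin. If $v$ is the place in Lemma \ref{glue}(2), choose them to form a basis at $\xi'$ as well.

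Replace the rows belonging to $Y_p$ by the coefficients of order less than $n_p$ of the series
\[f_j=\lambda_j\bigl(p^{bk}F(z')\bigr)\in R_v .\]
This operation is block triangular, with diagonal blocks $p^{bk}$ times a fixed invertible matrix. So it changes $\log|\Delta|_v$ by $\cE$. All entries are now integral over an unramified extension. Thus $\log|\Delta|_v\leq\cE$.

At the place in Lemma \ref{glue}(2) we can do better. Put $f_0=F(z_0(t))\in R_v$, the series on the germ $x$. The equality $x(\xi)=x_B(\xi')$ gives a relation
\[f_0(\xi)=\sum_j c_jf_j(\xi'),\]
where the $c_j$ do not depend on $F$ and $\val(c_j)\geq-O(k)$. Truncate $f_0$ at order $n$ and the $f_j$ at order $n_p$. The relation survives modulo elements of valuation at least $e=n/(2p)-O(k)$. So all columns lie in the sublattice defined by this congruence.

The colength of that sublattice is at least the colength of $\{f_0:\val f_0(\xi)\geq e\}$ among polynomials of degree less than $n$. Since $\xi$ is a Gauss point, this is at least
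\[\sum_\alpha\max\Bigl(0,\,e-\frac{|\alpha|}{2p}\Bigr)\geq\frac{n^{d+1}}{2p\,(d+1)!}-\cE .\]
Hence $\log|\Delta|_v\leq\cE-cn^{d+1}(\log p)/p$.

Together with \eqref{cost}, the product formula now gives
\[0\leq n^{d+1}\Bigl(C+\sum_{p\in\cP_0}\frac{C-c\log p}{p}\Bigr)+\cE .\]
As $\cP$ has positive density, we can choose $\cP_0$ so that the bracket is negative. A small $\epsilon$ then gives a contradiction.
\end{proof}

\section{Fullness on tensor categories}

\subsection{Exterior powers}

\begin{lemma}\label{link}
Let $A$ be standard. Suppose that some $\fl_\lambda$ is $\fsl_n$, $n\geq5$, acting by $\Lambda^k$ with $2\leq k\leq n-2$. Then $\fg_\tau=\fm_\tau$ for all $\tau$.
\end{lemma}
\begin{proof}
All the $\fl_\lambda$ and $\fl_{v,\tau}$ have the same weight polytope, since it is read off from Frobenius eigenvalues. The only reflections preserving this polytope are the transpositions of $S_n$. No proper reflection subgroup of $S_n$ has full rank. So each $\fl_{v,\tau}$ is $\fsl(W)$ acting on $U_\tau=\Lambda^kW$, over $\Qb_p$, with $\dim W=n$.

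Let $v$ be good and $\tau$ non-compact. We show that $\fl_{v,\tau}\subset\fg_\tau$. Let $\mathfrak d$ be the projection of $\Lie D_v$ to $\fm_\tau$. It lies in $\fl_{v,\tau}\cap\fg_\tau$ by Proposition \ref{irr}. It contains the Cartan subalgebra $\ft$ defined by $\pi$. So it is spanned by $\ft$ and some matrix units $e_{ij}$. Join $i$ and $j$ by an edge when $e_{ij}\in\mathfrak d$.

Suppose that this graph is disconnected. Then $\mathfrak d$ preserves a nontrivial decomposition $W=W'\oplus W''$. A cocharacter of $D_v$ splitting the filtration has two weights on $\Lambda^kW$. So on $W$ it has one weight of multiplicity one, say in $W'$, and another of multiplicity $n-1$. The subspaces $\Lambda^iW'\otimes\Lambda^{k-i}W''$ are $\pi$-stable, and $\Fil\cap U_\tau$ is the sum of its intersections with them. By Proposition \ref{slope} with $\Xi=\Fil\cap U_\tau$, it occupies the same proportion of each. But that proportion is $i/\dim W'$ for all $i$, or $1-i/\dim W'$ for all $i$, and at least two values of $i$ occur. So the graph is connected.

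Let $e_{ij}\in\mathfrak d$ and $h=[e_{ij},e_{ji}]\in\ft$. Let $f$ be the orthogonal projection of $e_{ji}$ to the semisimple algebra $\fg_\tau$. Then $(e_{ij},h,f)$ is an $\fsl_2$-triple, so $f=e_{ji}$. These elements generate $\fsl(W)$. Thus $\fl_{v,\tau}\subset\fg_\tau$.

If equality always holds, Proposition \ref{leaf} finishes the proof. Suppose that the inclusion is strict for some $v$ and $\tau$. By Dynkin's classification \cite{Dy}, the only subalgebras of $\fsl(\Lambda^kW)$ properly containing $\fsl(W)$ are the full special linear, orthogonal or symplectic algebras. If $\fg_\tau\neq\fm_\tau$, then $\fm_\tau=\fsl(U_\tau)$ and $U_\tau\simeq U_\tau^\vee$ over $\fg$. This contradicts Lemma \ref{twist}. So $\fg_\tau=\fm_\tau$ for one $\tau$, and hence for all.
\end{proof}

\subsection{Abelian varieties}
From now on $A$ is an arbitrary abelian variety over a number field.

\begin{defn}\label{exc}
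We call $A$ {\it spin-exceptional} if there are a prime $\ell$, a simple ideal $\fm_1$ of $\fm\otimes\Qb_\ell$ and an $\fm_1$-module $U$ occurring in $A$ with the following property. The projection of $\Lie L_\ell$ to $\fm_1$ is a proper subalgebra, isomorphic to $\fso_n$ with $n\geq9$, and it acts on $U$ by a spin or half-spin representation.
\end{defn}

\begin{lemma}\label{sixteen}
A spin-exceptional abelian variety violates the Mumford--Tate conjecture. It has a geometrically simple factor of dimension divisible by $16$.
\end{lemma}
\begin{proof}
The first assertion is clear. Let $U\otimes U'$ be an irreducible constituent of $H^1(A_0)$, for a simple factor $A_0$. All constituents of $H^1(A_0)$ are Galois conjugate, and $\dim U$ is a power of $2$ which is at least $16$. Suppose that $32$ does not divide $2\dim A_0$. Then $\dim U=16$, and both $\dim U'$ and the number of constituents are odd. So the polarization makes one constituent, and hence each, symplectic. Then $U$ is symplectic. But the spin representation of $\fso_9$ is orthogonal, and the half-spin representations of $\fso_{10}$ are not self-dual.
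\end{proof}

\begin{thm}\label{pure}
If $A$ is not spin-exceptional, then $G=M$. In particular every Ogus class on a power of $A$ is a Hodge class.
\end{thm}
\begin{proof}
We first show that $\fg$ maps onto each simple ideal $\fm_1$. Choose an $\fm_1$-module $U$ occurring in $A$, and pass to $A_U$. By Proposition \ref{tensor} some $\fl_\lambda$ is simple.

Suppose that $\fl_\lambda=\fm_\lambda$. Then the Frobenius torus at a good place shows that $\fg_\tau$ has maximal rank in $\fm_\tau$. By the theorem of Borel and de Siebenthal, a proper connected reductive subgroup of maximal rank commutes with a non-central element. So it cannot be irreducible on $U_\tau$. Proposition \ref{irr} therefore gives $\fg_\tau=\fm_\tau$.

Suppose that $\fl_\lambda\neq\fm_\lambda$. By (F2) and the list of minuscule representations, there are four possibilities.
\begin{enumerate}
\item The algebra $\fl_\lambda$ is $\fsp(U_\lambda)$ or $\fso(U_\lambda)$. Then $\fm_\lambda=\fsl(U_\lambda)$, and Lemma \ref{twist} for $U_\lambda$ and its dual gives a contradiction.
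\item The algebra $\fl_\lambda$ is $\fso_7$ in its spin representation. Then $\fm_\lambda$ is $\fsl_8$ or $\fso_8$. The first is excluded as in (1). In the second, one half-spin representation of $\fso(U_\lambda)$ becomes isomorphic to $U_\lambda$ over $\fl_\lambda$. This again contradicts Lemma \ref{twist}.
\item The algebra $\fl_\lambda$ is $\fsl_n$, $n\geq5$, acting by $\Lambda^k$ with $2\leq k\leq n-2$. Then Lemma \ref{link} gives $\fg_\tau=\fm_\tau$.
\item The algebra $\fl_\lambda$ is $\fso_n$, $n\geq9$, in a spin or half-spin representation. This is excluded by hypothesis.
\end{enumerate}

Return to $A$. Suppose that $\fg$ does not map onto $\fm^{\rm ad}$. By Goursat's lemma, its image in the product of two simple ideals is the graph of an isomorphism. An admissible module of the first ideal then becomes isomorphic over $\fg$ to a module of the second. This contradicts Lemma \ref{twist}. Thus $G\supset M^{\rm der}$.

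Finally, $G$ contains a conjugate of the $\Q$-torus $T$ in the proof of Lemma \ref{twist}. That torus maps onto $M/M^{\rm der}$, since it contains a conjugate of the Hodge cocharacter. So $G=M$. The Hodge classes and the Ogus classes in any tensor space therefore have the same dimension over $\Q$. By (F1) they coincide.
\end{proof}

\subsection{The main Theorem}
Let $\mathsf M$ be a $1$-motive over $K$. Let $\langle\mathsf M\rangle$ be the Tannakian category of Nori motives generated by $\mathsf M$ and $\Q(1)$. Over an algebraically closed subfield of $\C$, its motivic Galois group is the Mumford--Tate group $P$ of $\mathsf M\oplus\Q(1)$ \cite{An2}. The Ogus realization of $1$-motives extends to Nori motives \cite{CLM}. So the Ogus group $G$ of $\mathsf M\oplus\Q(1)$ is a subgroup of $P$.

\begin{thm}\label{main}
Suppose that the abelian part of $\mathsf M$ is not spin-exceptional. Then $G=P$, and the Ogus realization $\langle\mathsf M\rangle\to\Og(K)$ is fully faithful. This holds in particular if the abelian part has no geometrically simple factor of dimension divisible by $16$, or if it satisfies the Mumford--Tate conjecture.
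\end{thm}
\begin{proof}
The last sentence is Lemma \ref{sixteen}. Morphisms over $K$ are the Galois invariant morphisms over $\Qb$, in both categories. So it suffices to show that $G=P$.

By Theorem \ref{pure}, $G$ maps onto the reductive quotient of $P$. (If the abelian part is zero, that quotient is $\mathbb G_m$ and this is clear.) Let $\fn$ be the Lie algebra of the unipotent radical of $P$, and suppose that $\fg\cap\fn\neq\fn$. Then the image of $\fg\cap\fn$ in $\fn/[\fn,\fn]$ is a proper Ogus subobject. The group $P$ acts on $\fn/[\fn,\fn]$ through its reductive quotient. So this subobject is a submotive, by Theorem \ref{pure}. Let $\fn'\subsetneq\fn$ be its inverse image.

Let $\mathsf E\subset\End(\mathsf M)$ be the submotive of the internal endomorphisms that preserve the weight filtration and act on each $\operatorname{gr}_i$ by $i$ times a common scalar. Then $\mathsf E/\fn'$ is an extension of $\Q(0)$ by $W_{-1}\End(\mathsf M)/\fn'$. Its Hodge types are among $(0,0)$, $(-1,0)$, $(0,-1)$ and $(-1,-1)$. So its Hodge realization is that of a complex $1$-motive \cite[10.1.3]{De0}. By \cite{An2} this identification is motivic. In particular all conjugates of that $1$-motive under $\operatorname{Aut}(\C/\Qb)$ are isogenous. Hence it is defined over $\Qb$, and $\mathsf E/\fn'$ is a $1$-motive over a number field.

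The group $G$ contains a Levi subgroup of $P$. Let $w\in\mathsf E_{\rm dR}$ be the derivative of the central weight cocharacter of that Levi subgroup. Then $G$ fixes $w$ modulo $\fg\cap\fn$, and hence modulo $\fn'$. So the extension $\mathsf E/\fn'$ splits in the Ogus category. The Ogus realization is fully faithful on $1$-motives up to isogeny \cite{ABB}, so the extension splits as a motive.

A splitting is unique, for weight reasons. Therefore $P$ fixes $w$ modulo $\fn'$, and $[\fn,w]\subset\fn'$. But $\operatorname{ad}w$ is invertible on $\fn$. This contradicts $\fn'\neq\fn$.
\end{proof}

\begin{examples}\label{ex}
(a) Ogus's conjecture holds for any product of abelian varieties of dimension at most $15$. So it holds for any product of curves of genus at most $15$, over any number field.

(b) Let $\End(A_{\Qb})=\Z$. Then $H^1(A,\Qb)$ is a tensor product of Galois conjugate modules. So $A$ can be spin-exceptional only if its dimension is a power of $2$ which is at least $16$. In dimension $10$, Pink's results \cite{Pi} leave open the possibility that $M=\mathrm{GSp}_{20}$ while $L_\ell$ acts through $\Lambda^3$ of $\mathrm{SL}_6$. We do not exclude this. Lemma \ref{link} shows that $G=M$ even then.
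\end{examples}

\begin{remark}\label{stop}
Proposition \ref{leaf} makes no assumption on the type of $\fg_\tau$. What is missing for spin representations is the inclusion $\fl_{v,\tau}\subset\fg_\tau$. If the local Galois group preserves an orthogonal decomposition of the vector representation, the spin representation can break into pieces of which the Hodge filtration occupies exactly half. This is the case of equality in Proposition \ref{slope}, and we cannot rule it out.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An1} Y. Andr\'e: Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, {\it Compositio Math.} {\bf 82} (1992) 1-24.

\bibitem{An} Y. Andr\'e: {\it Une introduction aux motifs}, Panoramas et Synth\`eses {\bf 17}, Soc. Math. France, 2004.

\bibitem{An2} Y. Andr\'e: A note on 1-motives, {\it Int. Math. Res. Not.} (2021); arXiv:1807.09121.

\bibitem{ABB} F. Andreatta, L. Barbieri-Viale \& A. Bertapelle: Ogus realization of 1-motives, {\it J. Algebra} {\bf 487} (2017) 294-316.

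\bibitem{Be} P. Berthelot: G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$, {\it M\'em. Soc. Math. France} {\bf 23} (1986) 7-32.

\bibitem{Bl} D. Blasius: A $p$-adic property of Hodge classes on abelian varieties, in {\it Motives}, Proc. Sympos. Pure Math. {\bf 55}, Part 2 (1994) 293-308.

\bibitem{Bo} J.-B. Bost: Algebraic leaves of algebraic foliations over number fields, {\it Publ. Math.} IHES {\bf 93} (2001) 161-221.

\bibitem{BC} J.-B. Bost \& F. Charles: Quasi-projective and formal-analytic arithmetic surfaces, arXiv:2206.14242.

\bibitem{CLM} B. Chiarellotto, C. Lazda \& N. Mazzari: The filtered Ogus realisation of motives, {\it J. Algebra} {\bf 527} (2019) 348-365.

\bibitem{Co} J. Commelin: The Mumford--Tate conjecture for products of abelian varieties, {\it Algebr. Geom.} {\bf 6} (2019) 650-677.

\bibitem{De0} P. Deligne: Th\'eorie de Hodge III, {\it Publ. Math.} IHES {\bf 44} (1974) 5-77.

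\bibitem{De1} P. Deligne: Vari\'et\'es de Shimura, Proc. Sympos. Pure Math. {\bf 33}, Part 2 (1979) 247-289.

\bibitem{De2} P. Deligne: Hodge cycles on abelian varieties, in Lect. Notes in Math. {\bf 900}, Springer (1982) 9-100.

\bibitem{De3} P. Deligne: Cat\'egories tannakiennes, in {\it The Grothendieck Festschrift II}, Birkh\"auser (1990) 111-195.

\bibitem{Dy} E. B. Dynkin: Maximal subgroups of the classical groups, {\it Amer. Math. Soc. Transl.} (2) {\bf 6} (1957) 245-378.

\bibitem{EY} B. Edixhoven \& A. Yafaev: Subvarieties of Shimura varieties, {\it Ann. of Math.} {\bf 157} (2003) 621-645.

\bibitem{Fa1} G. Faltings: Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, {\it Invent. Math.} {\bf 73} (1983) 349-366.

\bibitem{Fa2} G. Faltings: Integral crystalline cohomology over very ramified valuation rings, {\it J. Amer. Math. Soc.} {\bf 12} (1999) 117-144.

\bibitem{Fg} L. Fargues: La filtration canonique des points de torsion des groupes $p$-divisibles, {\it Ann. Sci.} ENS {\bf 44} (2011) 905-961.

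\bibitem{Ka} B. Kahn: The fullness conjectures for products of elliptic curves, with an appendix by C. Demarche, arXiv:2303.06690.

\bibitem{Ke} K. S. Kedlaya: Full faithfulness for overconvergent $F$-isocrystals, in {\it Geometric aspects of Dwork theory}, de Gruyter (2004) 819-835.

\bibitem{Ki1} M. Kisin: Integral models for Shimura varieties of abelian type, {\it J. Amer. Math. Soc.} {\bf 23} (2010) 967-1012.

\bibitem{Ki2} M. Kisin: Mod $p$ points on Shimura varieties of abelian type, {\it J. Amer. Math. Soc.} {\bf 30} (2017) 819-914.

\bibitem{Og} A. Ogus: Hodge cycles and crystalline cohomology, in Lect. Notes in Math. {\bf 900}, Springer (1982) 357-414.

\bibitem{Ph} P. Philippon: Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, {\it Bull. Soc. Math. France} {\bf 114} (1986) 355-383.

\bibitem{Pi} R. Pink: $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture, {\it J. Reine Angew. Math.} {\bf 495} (1998) 187-237.

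\bibitem{Pr} G. Prasad: Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, {\it Bull. Soc. Math. France} {\bf 110} (1982) 197-202.

\bibitem{Se} J.-P. Serre: Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981, in {\it \OE uvres IV}, Springer, 2000.

\bibitem{Ta} Y. Tang: Cycles in the de Rham cohomology of abelian varieties over number fields, {\it Compositio Math.} {\bf 154} (2018) 850-882.

\bibitem{Va} A. Vasiu: Some cases of the Mumford--Tate conjecture and Shimura varieties, {\it Indiana Univ. Math. J.} {\bf 57} (2008) 1-75.

\bibitem{XY} J. Xie \& Z. Yang: Faltings' isogeny theorem via equidistribution, arXiv:2609.10302.

\end{thebibliography}
\end{document}
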